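# Delocalization in interacting bosonic chains and lattices with random or quasi-random disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider lattice bosons with an on-site repulsion in an arbitrary bounded potential, for instance a random or almost-Mathieu potential which localizes all the one-particle states. We prove that at large density the interaction destroys localization in the ground state. In one dimension the 2-point function is bounded below by a small inverse power of the distance. In two or more dimensions there is Bose–Einstein condensation. The proof is a multiscale analysis of the world lines in which all terms are positive, and it uses no spatial symmetry.

## 1. Introduction and main results

### 1.1 Introduction

The localization of a single quantum particle by disorder [A] is well understood. All the eigenfunctions decay exponentially for a random potential in one dimension [KS], and for a strong random potential in any dimension [AM]. The same holds for the almost-Mathieu potential $u\cos 2\pi(\omega x+\theta)$, for almost every $\omega,\theta$, when $u$ exceeds twice the hopping [J].

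What a many-body interaction does to this picture is much less clear, and the rigorous results mostly concern regimes in which localization survives. This is the case for a fixed number of particles at strong disorder [AW, KN], for the random XXZ chain in fixed energy intervals [EK], and for spin chains at all energies under a hypothesis on level statistics [I]; see [H] for a review. At positive density, Mastropietro [M] proved exponential decay of the zero temperature correlations of fermions in an almost-Mathieu potential, for weak hopping and interaction. For impenetrable bosons in a random potential see [SW].

The other half of the question is whether an interaction can *destroy* localization in the ground state. Giamarchi and Schulz [GS] predicted that it can, even in one dimension, where a localized phase and a phase with power law correlations should both occur. Fisher, Weichman, Grinstein and Fisher [FWGF] proposed the corresponding phase diagram for the disordered Bose–Hubbard model in any dimension. With a quasi-periodic potential, the delocalized phase is seen numerically [R], and delocalization by repulsion has been observed with cold atoms [D].

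We are not aware of a proof that this phase exists. Reflection positivity gives condensation for hard-core bosons at half filling [KLS, ALSSY], but it requires a symmetry which disorder breaks. Disordered bosons have been treated in Gross–Pitaevskii scaling limits [SYZ], where the interaction vanishes as the number of particles grows. The closest results for one dimension concern classical models: the Kosterlitz–Thouless phase was constructed by Fröhlich and Spencer [FS1], and Garban and Sepúlveda [GaS] proved roughness of the integer-valued Gaussian field with arbitrary shifts, which play the role of the disorder.

In this paper we prove that the delocalized phase exists in the Bose–Hubbard model, at fixed couplings and uniformly in the volume. Informally:

*However strong the bounded potential and however weak the repulsion, at large enough density the ground state is not localized. It has quasi-long-range order in one dimension and long-range order in higher dimensions.*

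Several ideas in the proof come from earlier work. The neutralization of charges scale by scale, and its absence in higher dimensions, are due to Fröhlich and Spencer [FS1, FS2]; here their complex translations are replaced by a decomposition into positive terms. Deforming a configuration in two opposite directions goes back to Pfister [P], and keeping rare bad regions rigid during the deformation to [ISV]. We also use auxiliary variables as in [ES] and a decomposition of sparse sets as in [G].

### 1.2 The model

Let $\Lambda\subset\mathbb Z^d$ be a finite box, let $b_x^+,b_x$ be bosonic creation and annihilation operators, and $n_x=b^+_xb_x$. The Fock space Hamiltonian is

$$
H=-\varepsilon\sum_{|x-y|=1}b^+_xb_y+\sum_{x}\Big[\frac U2(n_x-\rho)^2+V_xn_x\Big],\qquad \varepsilon,U>0, \tag{1.1}
$$

with $x,y\in\Lambda$ and $V_x$ real. Up to a constant, this is the Bose–Hubbard Hamiltonian with chemical potential $U(\rho-\frac12)$. We will see that $\rho$ is approximately the density.

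$H$ conserves the number of particles. By the Perron–Frobenius theorem, in each sector it has a unique ground state, with positive components in the occupation basis. We call $E(H)$ the lowest energy on the whole Fock space, and $\Psi$ the ground state of any sector in which $E(H)$ is attained. The zero temperature grand canonical state is a mixture of such states. We write $\langle\cdot\rangle$ for the expectation in $\Psi$, and

$$
S(x,y)=\langle b^+_xb_y\rangle=S(y,x).
$$

As $\langle b_x\rangle=0$, this is the truncated 2-point function.

### 1.3 Main results

**Theorem 1.1.** *Let $d\ge1$, $\varepsilon,U>0$ and $\eta\in(0,1)$. There are $\rho_0$ and $C$, depending only on these parameters, such that the following holds for every $\rho\ge\rho_0$, every box $\Lambda$, every potential with*

$$
\sup_x|V_x|\le U\sqrt\rho/10, \tag{1.2}
$$

*and all $x\neq y$.*

1. *If $d=1$ and $\operatorname{dist}(x,\Lambda^c)\ge C|x-y|^3$, then*
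$$S(x,y)\ge(1-\eta)\,\rho\,|x-y|^{-\eta}.$$

2. *If $d\ge2$ and $\operatorname{dist}(x,\Lambda^c)\ge C|x-y|$, then*
$$S(x,y)\ge(1-\eta)\,\rho .$$

The bounds are uniform in $\Lambda$, so they hold in every thermodynamic limit of ground states. Any bounded potential satisfies (1.2) for large $\rho$. The theorem therefore covers every realization of a bounded random potential, and the almost-Mathieu potential for every amplitude, frequency and phase. No Diophantine condition is needed.

For $d=1$ the 2-point function is not even summable, in contrast with the exponential decay proved in [M] for fermions in the same potential. For $d\ge2$ and $\Lambda$ a cube, testing $S$ on the indicator of a smaller central cube gives an eigenvalue at least $c\rho|\Lambda|$, which is Bose–Einstein condensation. Since $S\le\max_x\langle n_x\rangle=\rho+O(\sqrt\rho)$ by Lemma 2.1, the second bound is optimal up to $\eta$. Condensation for $V=0$ has its own literature, and we claim no priority for that special case; the point here is the arbitrary potential.

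Some condition on the density is necessary, as for very negative $\rho$ the ground state is the vacuum. We do not locate the transition. We also do not treat the analogous phase predicted in [GS] for fermions with strong attraction, since our proof uses large occupation numbers.

### 1.4 World lines and integer currents

We first describe the representation on which the proof is based, and the difficulty it presents. Set

$$
D=d+1,\qquad\tau=\rho^{-2/3},\qquad\lambda=\varepsilon\rho\tau .
$$

In the basis $\prod_x(b^+_x)^{n_x}|0\rangle$, the operator $b_x$ has matrix element $n_x$ and $b_x^+$ has matrix element $1$. We insert $e^{-M\tau(H-E(H))}$, with $M$ large, on both sides of the observable and expand in the hopping. This gives a sum over paths $n_x(t)$, $|t|\le M\tau$. Up to a constant, the weight of a path is the product of:

- a factor $\varepsilon n_x$ for each hop out of $x$, evaluated just before the hop;
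- the factor $\exp(-\sum_x\int W_x(n_x(t))dt)$, with $W_x(n)=\frac U2(n-\rho)^2+V_x(n-\rho)$;
- positive factors depending on the initial and final configurations.

We call $\mathbb P$ the resulting probability on paths when no observable is inserted.

A *cell* $z=(x,x_0)\in\mathbb Z^D$ represents the site $x$ during the time interval $[x_0\tau,(x_0+1)\tau)$. Edges of $\mathbb Z^D$ are oriented in the positive coordinate directions, and each carries an integer current $j_e$. On the time-like edge from $(x,x_0-1)$ to $(x,x_0)$ we set $j_e=n_x(x_0\tau)$. On a space-like edge $j_e=k_e^+-k_e^-$, where $k^\pm_e$ are the numbers of forward and backward hops in that time interval. Particle conservation reads $\operatorname{div}j=0$, the divergence being outflow minus inflow.

To each space-like edge we attach two infinite sequences of independent times, uniform in its time interval, and we let the hops occur at the first $k_e^+$ and $k_e^-$ of them. The time integrals then give a *Poisson factor* $\lambda^k/k!$ for each direction, and each hop keeps a factor $n_x/\rho$.

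Fix a box $Q$ of cells which does not touch the boundary of the space-time region. Let $\mathfrak a$ denote the collection of all the sequences, all the $k_e^-$, and the currents on the edges not contained in $Q$. Given $\mathfrak a$, a path is determined by $j$. For $z\in Q$ and arbitrary integer values of the $2D$ currents at $z$, we compute $n_x(t)$ in the cell from the incoming time-like current and the hops. We set

$$
f_z(j)=\prod_{e}\frac{\lambda^{k_e^+}}{k_e^+!}\;\cdot\;e^{-\int W_x(n_x(t))dt}\prod_{\text{hops out of }x}\frac{n_x}{\rho}, \tag{1.3}
$$

where $e$ runs over the space-like edges starting at $z$, and the integral and the hops refer to the cell. We put $f_z=0$ if some $k^+_e$ at $z$ or some $n_x(t)$ is negative. If $\operatorname{div}j(z)=-1$, we include a further factor $n_x/\rho$, evaluated at the end of the cell.

All the remaining weights form a positive measure $\nu(d\mathfrak a)$. Define

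$$
Z(q)=\int\nu(d\mathfrak a)\sum_{j:\ \operatorname{div}j=q}\ \prod_{z\in Q}f_z(j).
$$

If $z_1=(x,-1)$, $z_2=(y,-1)$ and $q=\delta_{z_1}-\delta_{z_2}$, then $S(x,y)=\rho Z(q)/Z(0)$ and $S(y,x)=\rho Z(-q)/Z(0)$. Hence

$$
S(x,y)=\rho\,\frac{\sqrt{Z(q)Z(-q)}}{Z(0)} . \tag{1.4}
$$

We must therefore send a unit of current from $z_1$ to $z_2$ at small cost. Sending it along one line costs a factor exponential in $|x-y|$. A real current could be spread out, at a cost given by its energy, which is logarithmic for $D=2$ and bounded for $D\ge3$. The obstruction is that currents are integers, and in an insulator this obstruction prevails. Removing it by Poisson summation produces vortices, whose weights are complex because of $V$. Moreover the constraint $n_x\ge0$ rules out the uniform bounds on complex translations used in [FS1].

We show instead that the weight is a positive mixture of weights for *real* currents, in which integrality is felt only at rare defects. For $D\ge3$ the current can go around the defects. For $D=2$ they must first be neutralized.

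## 2. Proof of Theorem 1.1

Edges and plaquettes are located at their centres, and $B(c,r)$ is a Euclidean ball. The parameters are chosen in the following order. First $\delta=e^{-200}$. Then $L_0$, and after it $R$, are taken large depending on $d$ and $\eta$. Next

$$
K=2R+4D,\qquad p=\tfrac12L_0^{-5D},
$$

and finally $\rho_0$ is taken large. In §§2.2–2.7 the constants $C$ depend only on $D$, unless otherwise stated.

### 2.1 Bounds on the world lines

**Lemma 2.1.** *Let $H'$ be as in (1.1), with symmetric hopping amplitudes $\varepsilon_{xy}\in(0,2\varepsilon]$ and a potential $|V'_x|\le W$. In its ground state,*

$$
|\langle n_x\rangle'-\rho|\le\tfrac12+(W+4d\varepsilon)/U .
$$

*Proof.* Let $T$ be the isometry which raises $n_x$ by one. Applied to the positive ground state $\Psi'$, it does not increase the kinetic energy, because the hopping matrix elements increase with $n_x$. It changes the remaining energy by $U(\langle n_x\rangle'-\rho+\frac12)+V'_x$. This must be nonnegative, which gives the lower bound.

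The inequality $\langle b_x^+[H',b_x]\rangle'\ge0$ reads

$$
U\langle n_x(n_x-\rho-\tfrac12)\rangle'+V'_x\langle n_x\rangle'\le\sum_y\varepsilon_{xy}\langle b_x^+b_y\rangle' .
$$

Choose $x$ where $\langle n_x\rangle'$ is maximal. The right side is at most $4d\varepsilon\langle n_x\rangle'$, and $\langle n_x^2\rangle'\ge(\langle n_x\rangle')^2$. This gives the upper bound. ∎

We say that a cell $z\in Q$ is *regular* for a path if

$$
f_z(j')\ge(1-p)f_z(j)
$$

for all integer currents $j'$ with $|j'_e-j_e|\le K$ on the edges at $z$. No condition is imposed on $\operatorname{div}j'$.

**Lemma 2.2.** *For $\rho$ large and every $A\subset Q$,*
$$\mathbb P(\text{no cell of }A\text{ is regular})\le p^{|A|}.$$

*Proof.* Let $\kappa=\rho^{-1/12}$. We consider three kinds of events:

- (a) at a cell: $|\tau^{-1}\int(n_x(t)-\rho)dt|>\sqrt\rho$;
- (b) at a space-like edge: $k_e^+$ or $k_e^-$ exceeds $(1+\kappa)\lambda$;
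- (c) at a space-like edge: $k^+_e<(1-3\kappa)\lambda$, while (a) does not occur at its endpoints and (b) does not occur on the edges at these endpoints.

Suppose that (a) does not occur at $z$ and (b) does not occur on its edges. Since $\lambda=O(\rho^{1/3})$, we have $|n_x(t)-\rho|\le2\sqrt\rho$ throughout the cell. Change the time-like currents and the numbers $k^\pm$ by at most $m\le\rho^{1/8}$, keeping them nonnegative. Then $n_x(t)$ changes by $O(m)$, and $O(m)$ hops are added or removed. By (1.2), the part of $f_z$ other than the Poisson factors is multiplied by

$$
1+O\big(\tau m\sqrt\rho+\lambda m/\rho+m/\sqrt\rho\big)=1+O(\rho^{-1/24}). \tag{2.1}
$$

If also $k_e^+\ge(1-3\kappa)\lambda$ on the edges at $z$, a change by at most $K$ multiplies the Poisson factors by $1+o(1)$, so that $z$ is regular. Hence one of (a), (b), (c) occurs within distance 2 of every irregular cell.

We now bound the probability of $N$ events of the same kind, located at disjoint sets of cells. Let $X$ be a linear combination of the integrals in (a) and of the numbers of hops. Then

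$$
\mathbb E\,e^X=\Big\langle\Psi,\prod_{x_0}e^{-\tau(H_{x_0}-E(H))}\Psi\Big\rangle ,
$$

where the product is time ordered and $H_{x_0}$ is $H$ with modified potential and hopping amplitudes. Let $H'_{x_0}$ be its Hermitian part. We have $\|e^{-\tau H_{x_0}}\|\le e^{-\tau E(H'_{x_0})}$, and the variational principle gives

$$
\mathbb E\,e^X\le\exp\Big(\tau\sum_{x_0}\langle H-H'_{x_0}\rangle'\Big), \tag{2.2}
$$

each expectation being taken in the ground state of $H'_{x_0}$.

For (a), fix the signs of the $N$ deviations and take $X=\beta\sum\pm\int(n_x-\rho)dt$, with $\beta=U\sqrt\rho/4$. Lemma 2.1 gives $|\langle n_x\rangle'-\rho|\le\sqrt\rho/2$, so that $\mathbb E e^X\le e^{N\beta\tau\sqrt\rho/2}$. By Markov's inequality the probability is at most $(2e^{-U\rho^{1/3}/8})^N$.

For (b), fix the $N$ directions and take $X=\frac\kappa2\sum k_e^\pm$. This multiplies the corresponding amplitudes by $e^{\kappa/2}$. By Lemma 2.1, $\langle b_x^+b_y\rangle'\le\rho+\sqrt\rho$. The probability is then at most

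$$
2^N\exp\Big(N\lambda\big[(e^{\kappa/2}-1)(1+\rho^{-1/2})-\tfrac\kappa2(1+\kappa)\big]\Big)\le\big(2e^{-\lambda\kappa^2/8}\big)^N,
$$

and $\lambda\kappa^2=\varepsilon\rho^{1/6}$.

For (c), increase both $k_e^+$ and $k_e^-$ by $m=\lfloor\rho^{1/8}\rfloor$ on each of the $N$ edges. This map is injective and preserves all the currents. As $m/\lambda=o(\kappa)$, the Poisson factors of each edge are multiplied by at least

$$
\big[(1-3\kappa+m/\lambda)(1+\kappa+m/\lambda)\big]^{-m}\ge(1+\kappa)^m .
$$

By (2.1), the other factors are multiplied by at least $\frac12$ per edge. The total weight of the image is at most $Z(0)$, so the probability is at most $(2(1+\kappa)^{-m})^N$. Here $m\kappa\sim\rho^{1/24}$.

In all cases the bound is at most $\exp(-N\rho^{1/25})$. If no cell of $A$ is regular, choose a nearby event for each cell, in at most $C^{|A|}$ ways. Among these events at least $|A|/C$ are of the same kind and have disjoint locations. The lemma follows. ∎

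The rest of the proof uses only (1.4) and Lemma 2.2.

### 2.2 Real currents and defects

Let $w$ be the probability density on $(-R,R)$ proportional to $\exp(-1/(1-\sigma^2/R^2))$, and put

$$
g(\sigma)=C_0R^{-2}(1-|\sigma|/R)^{-3}.
$$

Under $w$, the variable $R^2g(\sigma)$ has a law independent of $R$, with all moments finite. We have $|(\log w)''|\le CR^{-2}(1-|\sigma|/R)^{-3}$. Hence, for a suitable absolute constant $C_0$,

$$
\log w(\sigma+t)\ge\log w(\sigma)+t(\log w)'(\sigma)-g(\sigma)t^2\qquad\text{if }g(\sigma)t^2\le1 . \tag{2.3}
$$

**Lemma 2.3.** *Let $\mu$ be any probability law for finitely many variables $\sigma_e\in(-R,R)$, and let $\Theta_e$ be real numbers. Let $A$ be an event on which $g(\sigma_e)\Theta_e^2\le1$ for all $e$ and $\sum_eg(\sigma_e)\Theta_e^2\le\Gamma$. Then there is $Y\in\mathbb R$ such that, for all $|s|\le1$,*

$$
\int\prod_e\frac{w(\sigma_e+s\Theta_e)}{w(\sigma_e)}\,d\mu\ \ge\ \mu(A)\,e^{sY-\Gamma}.
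$$

*Proof.* Restrict the integral to $A$, and use (2.3) and Jensen's inequality. The number $Y$ is the conditional mean of $\sum_e\Theta_e(\log w)'(\sigma_e)$ given $A$. ∎

For a function $a$ on the oriented plaquettes of $Q$, let $\partial a$ be its boundary, which is a divergence free current. We enlarge the probability space by three independent families of independent variables:

- $\zeta_P$ uniform in $[0,1)$, for each plaquette $P$ of $Q$;
- $\sigma_e$ with density $w$, for each edge with an endpoint in $Q$;
- $u_z$ uniform in $(0,1)$, for each cell of $Q$.

We define

$$
J=j+\partial\zeta,\qquad o_e=J_e-\sigma_e,\qquad v_z=u_zf_z(j).
$$

Note that $|J_e-j_e|\le2D$. For any sources $q$ we have the identity

$$
Z(q)=\int\nu(d\mathfrak a)\,do\,dv\ \sum_{\operatorname{div}j=q}\int d\zeta\ \prod_ew(J_e-o_e)\prod_z\mathbf 1\{0<v_z\le f_z(j)\}. \tag{2.4}
$$

For $q=0$, the normalized integrand is the joint law just introduced.

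We now regard $(\mathfrak a,o,v)$ as fixed. A cell $z$ is a *defect* if $f_z(j')<v_z$ for some integer $j'$ with $|j'_e-o_e|\le R+2D$ on the edges at $z$. The set $\mathcal D_0$ of defects depends only on $(\mathfrak a,o,v)$. If $z$ is not a defect, its indicator in (2.4) equals 1 wherever the product of the $w$'s is nonzero, whatever $q$ is, and we omit it.

A regular cell with $u_z\le1-p$ is not a defect, by the choice of $K$. The $\sigma_e$ are independent of the path and of the $u_z$. Thus Lemma 2.2 gives, for distinct cells $z^1,\dots,z^m$ and any function $\Phi\ge0$ of the $\sigma_e$,

$$
\mathbb E\Big[\Phi\prod_i\mathbf 1\{z^i\in\mathcal D_0\}\Big]\le(2p)^m\,\mathbb E\Phi . \tag{2.5}
$$

For a real function $a$ on plaquettes, consider the map

$$
T_a(j,\zeta)=\big(j+\partial\lfloor\zeta+a\rfloor,\ \zeta+a-\lfloor\zeta+a\rfloor\big).
$$

It preserves $\operatorname{div}j$ and the measure $\sum_j\int d\zeta$, and it sends $J$ to $J+\partial a$. If $a$ vanishes on the plaquettes containing $z$, it does not change the currents $j_e$ at $z$.

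For $D=2$ we also use heights. Fix a divergence free integer current $j^0$ with the boundary values prescribed by $\mathfrak a$, and an integer current $\xi$ in $Q$ with $\operatorname{div}\xi=q$. Then $j=j^0+\xi+\partial h$ for a unique integer function $h$ on plaquettes. The variables in (2.4) become the real heights $\varphi=h+\zeta$, with Lebesgue measure, and $T_a$ is the translation $\varphi\to\varphi+a$. A different choice of $\xi$ only relabels $h$. In a ball without sources we may take $\xi=0$, so the factors supported there are the same as for $q=0$.

### 2.3 Multiscale integration

Let $L_{n+1}=L_n^{3/2}$. We construct sets $\mathcal D_0\supset\mathcal D_1\supset\cdots$.

An *$n$-island* is a nonempty subset of $\mathcal D_n$ of diameter at most $20L_n$, at distance greater than $L_{n+1}/2$ from the rest of $\mathcal D_n$. Distinct $n$-islands are disjoint. We call the lexicographically first point $c$ of an island its centre. The set $\mathcal D_{n+1}$ is obtained from $\mathcal D_n$ by removing some of its islands.

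For $D\ge3$ we remove all the islands, and we leave (2.4) unchanged.

For $D=2$ an island is removed only if it is neutralized, as follows. Take first $q=0$. At the beginning of step $n$ some heights have been integrated out, and the integrand is a product of nonnegative factors of three kinds:

1. *Edge factors* $w(J_e-o_e)$.
2. *Neutral factors*, which are invariant when the same real number is added to all their variables. Each is supported in $B(c,2L_k^{5/4})$, where $c$ is the centre of a $k$-island with $k<n$.
3. *Charged factors*, which are invariant when the same integer is added to all their variables. Each is supported within distance $L_n$ of a point of $\mathcal D_n$.

For $n=0$ there are no neutral factors, and the charged factors are the indicators of the defects.

An $n$-island whose centre is within $L_{n+1}$ of the boundary of $Q$ is not removed. For any other island set $r_i=100\cdot4^iL_n$, $1\le i\le m_n$, where $m_n$ is the largest $i$ with $r_i\le L_n^{5/4}$. Note that $m_n\ge\frac1{10}\log L_n$.

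At the $i$-th *attempt* we integrate out the remaining heights in $B(c,r_i)$. The integral of the product of the factors containing them is a function $F(\psi)$ of the neighbouring heights $\psi$. It is supported in $B(c,r_i+L_n)$ and satisfies $F(\psi+1)=F(\psi)$. We write

$$
F=N+(F-N),\qquad N(\psi)=\operatorname*{ess\,inf}_{s\in[0,1]}F(\psi+s). \tag{2.6}
$$

The factor $N$ is neutral. The factor $F-N$ is charged, and nonnegative almost everywhere.

The two terms in (2.6) are the two *outcomes* of the attempt. In the first term the attempt succeeds and the island is removed; all its charged factors have been absorbed in $N$. In the second term it fails, and we pass to attempt $i+1$. If all $m_n$ attempts fail, the island stays in $\mathcal D_{n+1}$.

Attempts for different $n$-islands involve different factors, so their order is irrelevant. Properties 1–3 hold again at the beginning of step $n+1$. The sets $\mathcal D_n$ are determined by $(\mathfrak a,o,v)$ and by the outcomes.

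We realize the outcomes as random variables on the probability space of §2.2: given all the heights and the earlier outcomes, an attempt succeeds with probability $N(\psi)/F(\psi)$. This does not alter the law of the original variables. Given $(\mathfrak a,o,v)$ and the outcomes so far, the remaining heights have a density proportional to the product of the current factors. Given also the remaining heights, the heights absorbed in a current factor have a law which depends only on the variables of that factor.

Finally, for any $D$, we define maps which shrink the islands to points. Let $a_k=4L_k^{5/4}$ and $b_k=L_{k+1}/4$. The balls $B(c,b_k)$ around the centres of the $k$-islands are disjoint. Let $\pi_k:\mathbb R^D\to\mathbb R^D$ be the identity outside these balls, and in each of them the radial map

$$
t\mapsto b_k\,(t-a_k)_+/(b_k-a_k).
$$

It moves points by at most $a_k$, and its Lipschitz constant is $(1-a_k/b_k)^{-1}$. Set $\Pi_n=\pi_{n-1}\circ\cdots\circ\pi_0$, with $\Pi_0$ the identity. For $L_0$ large:

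$$
\begin{gathered}
\Pi_n\text{ is 2-Lipschitz and moves points by at most }L_n;\\
\Pi_n\text{ is constant on }B(c,3L_k^{5/4})\text{ for every }k\text{-island with }k<n.
\end{gathered} \tag{2.7}
$$

Indeed $\sum_k a_k/b_k$ is small, and $\sum_{k<n}a_k\le8L_n^{5/6}\le L_n$. For the last assertion, note that $\Pi_k$ maps $B(c,3L_k^{5/4})$ into $B(c,a_k)$, which $\pi_k$ sends to a point.

### 2.4 Neutralization in one space dimension

In this subsection $D=2$. For a cell $z$ let $\mathcal A_n(z)$ be the event

$$
64\,r_i^{-2}\sum_{e\in B(z,2r_i)}g(\sigma_e)\le\delta/2\qquad\text{for all }i\le m_n .
$$

For each $i$, the left side has mean at most $CR^{-2}$. By the Marcinkiewicz–Zygmund inequality, its centred moment of order 22 is at most $(CR^{-2}/r_i)^{22}$. Thus, for $R$ large,

$$
\mathbb P(\mathcal A_n(z)^c)\le\sum_ir_i^{-22}\le L_n^{-20}. \tag{2.8}
$$

**Lemma 2.4.** *Let $z$ be at distance greater than $3L_{n+1}$ from the boundary of $Q$. Let $\mathcal F_n(z)$ be the event that $z$ belongs to an $n$-island which is not removed. Let $G$ be the product of two nonnegative functions:*

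- *a function of $(\mathfrak a,o,v)$ and of the outcomes of steps $\le n$, other than those of the $n$-island containing $z$;*
- *a function of the $\sigma_e$ with $e$ at distance greater than $L_{n+1}$ from $z$.*

*Then*

$$
\mathbb E\big[G\,\mathbf 1_{\mathcal F_n(z)}\big]\le\mathbb E\big[G\,(L_n^{-20}+4\cdot\mathbf 1_{\mathcal A_n(z)^c})\big].
$$

*Proof.* We treat the island of $z$ last in step $n$, and consider its $i$-th attempt. The charged factors involved are those of the island, or the one left by the previous attempt. They are supported in $B(c,r_i/3)$.

Let $\chi_0$ be the radial function which vanishes in $B(c,r_i/2)$, equals 1 outside $B(c,3r_i/4)$, and is linear in between. Put $\chi=\chi_0\circ\Pi_n$. By (2.7):

- $\chi=0$ on $B(c,r_i/3)$ and $\chi=1$ outside $B(c,r_i)$;
- $\chi$ is constant on the support of each neutral factor involved;
- $|(\partial\chi)_e|\le8/r_i$, and $(\partial\chi)_e=0$ outside $B(c,r_i)$.

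In the integral defining $F(\psi+s)$, we translate the integrated heights by $s\chi$. The charged and neutral factors are then the same as in $F(\psi)$, and only the edge factors change. Therefore

$$
\frac{F(\psi+s)}{F(\psi)}\ge\int\prod_e\frac{w(\sigma_e+s(\partial\chi)_e)}{w(\sigma_e)}\,d\mu_\psi .
$$

Here $\mu_\psi$ is the conditional law of the heights being integrated, given the other remaining heights and the earlier outcomes. The product is over the edge factors still present.

Let $A$ be the event that $\sum_eg(\sigma_e)(\partial\chi)_e^2\le\delta/2$, with the sum over the same edges. Since $|z-c|\le20L_n$, we have $\mathcal A_n(z)\subset A$. Lemma 2.3 gives

$$
F(\psi+s)\ge F(\psi)\,\mu_\psi(A)\,e^{sY-\delta/2},\qquad|s|\le1 .
$$

But $F(\psi\pm1)=F(\psi)$, so that $e^{-|Y|}\ge\mu_\psi(A)e^{-\delta/2}$. Inserting this back, we get $N\ge\mu_\psi(A)^2e^{-\delta}F$. The probability of failure thus satisfies

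$$
1-N/F\le\delta+2\mu_\psi(A^c). \tag{2.9}
$$

Every current factor, together with the edges absorbed in it, has diameter at most $4L_n^{5/4}$. Hence the conditional expectation of $G$, given the remaining heights and the earlier outcomes, does not depend on the heights being integrated. We may therefore replace $\mu_\psi(A^c)$ by $\mathbf 1_{A^c}$ inside the expectation.

Let $I_i$ be the indicator that $z$ belongs to an $n$-island whose first $i$ attempts fail. By (2.9),

$$
\mathbb E[GI_i]\le\delta\,\mathbb E[GI_{i-1}]+2\,\mathbb E[G\mathbf 1_{\mathcal A_n(z)^c}].
$$

We iterate this and use $\delta^{m_n}\le L_n^{-20}$. ∎

### 2.5 Bounds for the defects

**Lemma 2.5.** *Let $z^1,\dots,z^m\in Q$ be at mutual distances greater than $10L_n$. If $D=2$, assume also that they are at distance greater than $3L_n$ from the boundary of $Q$. Let $\Phi\ge0$ be a function of the $\sigma_e$ with $e$ at distance greater than $3L_n$ from all the $z^i$. Then*

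$$
\mathbb E\Big[\Phi\prod_i\mathbf 1\{z^i\in\mathcal D_n\}\Big]\le L_n^{-5Dm}\,\mathbb E\Phi .
$$

*Proof.* For $n=0$ this is (2.5). Assume it for $n$, and let the points and $\Phi$ satisfy the hypotheses for $n+1$.

If $z\in\mathcal D_n$ and $\mathcal D_n$ has no point $z'$ with $10L_n<|z-z'|\le L_{n+1}$, then $z$ belongs to an $n$-island. Therefore

$$
\mathbf 1\{z\in\mathcal D_{n+1}\}\le\mathbf 1_{\mathcal F_n(z)}+\sum_{z':\,10L_n<|z-z'|\le L_{n+1}}\mathbf 1\{z,z'\in\mathcal D_n\},
$$

where the first term is absent for $D\ge3$. We insert this for each $z^i$ and expand the product.

In each term we apply Lemma 2.4 to the factors $\mathbf 1_{\mathcal F_n(z^i)}$, one after the other. Each is replaced by $L_n^{-20}+4\cdot\mathbf 1_{\mathcal A_n(z^i)^c}$. This is a function of the $\sigma_e$ within distance $L_{n+1}$ of $z^i$, and it has mean at most $5L_n^{-20}$ by (2.8).

We include these functions in $\Phi$. The remaining points $z^i,z'$ then satisfy the hypotheses for $n$, so the inductive bound applies. Since the $\sigma_e$ are independent, the total is at most

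$$
\big(5L_n^{-20}\,\mathbf 1_{D=2}+CL_{n+1}^DL_n^{-10D}\big)^m\,\mathbb E\Phi .
$$

The bracket is at most $L_n^{-15D/2}=L_{n+1}^{-5D}$. ∎

### 2.6 A current avoiding the islands

Let $\ell=|z_1-z_2|=|x-y|$, and let $n_*$ be the first $n$ with $L_n\ge10(\ell+D)$. We perform the steps $n<n_*$.

We require $Q$ to contain $B(z_1,10L_{n_*+1})$ if $D=2$, and $B(z_1,10(\ell+D))$ if $D\ge3$. As $L_{n_*+1}\le C(L_0)\ell^{9/4}$, the hypotheses of Theorem 1.1 allow this.

Let $\mathcal G$ be the event that, for every $n\le n_*$, the set $\mathcal D_n$ has no point within distance $2L_{n+1}$ of $z_1$ or $z_2$. By Lemma 2.5, for $L_0$ large,

$$
\mathbb P(\mathcal G^c)\le C\sum_nL_{n+1}^DL_n^{-5D}\le\eta/4 . \tag{2.10}
$$

For a point $Y\in\mathbb R^D$ we write $d(Y)=\operatorname{dist}(Y,\{z_1,z_2\})$.

**Lemma 2.6.** *On $\mathcal G$ there are an integer current $\xi$ with $\operatorname{div}\xi=q$ and a real function $a$ on plaquettes, determined by the islands, with the following properties.*

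1. *Both are supported in $B(z_1,4\ell+D)$.*
2. *The current $\Theta=\xi+\partial a$ satisfies $|\Theta_e|\le C(1+d(e))^{1-D}$.*
3. *For each $k$-island with $k<n_*$, on the ball $B(c,2L_k^{5/4})$ we have $\xi=0$. On this ball $a$ is constant if $D=2$, and $a=0$ if $D\ge3$.*

*Proof.* On $\mathcal G$, the map $\pi_k$ is the identity within distance $L_{k+1}$ of the sources. By induction on the number of maps applied, a point $Y$ can be moved only by those $\pi_k$ with $L_{k+1}\le2d(Y)$, and its total displacement is at most

$$
\sum_{k:\,L_{k+1}\le2d(Y)}a_k\le d(Y)/10 .
$$

Consider the dual complex of $\mathbb Z^D$, made of the unit cubes centred at the cells. An edge $e$ has a dual face $e^*$ of dimension $D-1$, and a plaquette $P$ has a dual cell $P^*$ of dimension $D-2$. Let $\pi$ be the piecewise affine interpolation of $\Pi_{n_*}$ on the barycentric subdivision of this complex. It is $C$-Lipschitz, it is the identity near the sources, and

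$$
|\pi(Y)-Y|\le d(Y)/5 . \tag{2.11}
$$

By (2.7) it is constant on $B(c,2L_k^{5/4}+D)$ for each of the islands.

Let $X$ be uniformly distributed in $B(z_1,2\ell)$, and let $\gamma_X$ be the broken line from $z_1$ through $X$ to $z_2$. For almost every $X$ we can define $\xi^X_e$ as the signed intersection number of $\gamma_X$ with $\pi(e^*)$.

The divergence of $\xi^X$ at $z$ is the degree at $z_1$, minus the degree at $z_2$, of $\pi$ restricted to the cube around $z$. By (2.11), the linear homotopy from $\pi$ to the identity avoids the sources on the faces of the cubes. These degrees are therefore those of the identity, and $\operatorname{div}\xi^X=q$.

Fix a generic $X_0\in B(z_1,2\ell)$. The two triangles $z_1XX_0$ and $z_2X_0X$ form a surface with boundary $\gamma_X-\gamma_{X_0}$. Let $a^X_P$ be its signed intersection number with $\pi(P^*)$. The boundary of $e^*$ consists of the cells $P^*$ with $P\supset e$. With compatible orientations, the boundary formula for intersection numbers gives

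$$
\partial a^X=\xi^X-\xi^{X_0}.
$$

We take $\xi=\xi^{X_0}$ and let $a$ be the average of $a^X$ over $X$. Then $\Theta$ is the average of $\xi^X$.

All the lines and triangles lie in $B(z_1,2\ell)$, so (2.11) gives property 1.

The set $\pi(e^*)$ is a union of boundedly many flat simplices of bounded diameter, at distance at least $(1+d(e))/C$ from the sources. Seen from either source, the direction of $X$ has a bounded density on the sphere. The probability that one of the two segments of $\gamma_X$ meets one of these simplices is thus at most $C(1+d(e))^{1-D}$. This gives property 2.

Where $\pi$ is constant, $\pi(e^*)$ is a point, which a generic line misses; hence $\xi_e=0$. If $D\ge3$, generic triangles miss this point too, so $a_P=0$. If $D=2$, then $P^*$ is a point and $a_P$ depends only on $\pi(P^*)$. This gives property 3. ∎

### 2.7 The 2-point function

Let $\alpha$ denote $(\mathfrak a,o,v)$ together with the outcomes of all the attempts; for $D\ge3$ there are no attempts. We write $\int d\alpha$ for the integral over $(\mathfrak a,o,v)$ and the sum over outcomes.

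For $\alpha\in\mathcal G$, no attempt takes place near the sources. The splittings (2.6) can then be performed with the same functions $N$ and $F$ in the presence of the sources $\pm q$, by the last remark of §2.2. Call $Z_\alpha(0)$ and $Z_\alpha(\pm q)$ the integrals of the resulting products of factors. All the terms are nonnegative, so we may discard a branch of the expansion as soon as it violates the condition defining $\mathcal G$. This gives

$$
Z(\pm q)\ge\int_{\mathcal G}d\alpha\,Z_\alpha(\pm q). \tag{2.12}
$$

The law of $\alpha$ is $Z_\alpha(0)\,d\alpha/Z(0)$.

Fix $\alpha\in\mathcal G$ with $Z_\alpha(0)>0$, let $s=\pm1$, and take $\xi,a$ from Lemma 2.6. The map

$$
(j,\zeta)\mapsto T_{sa}(j+s\xi,\zeta)
$$

is a measure preserving bijection from the configurations without sources to those with sources $sq$. It sends $J$ to $J+s\Theta$. For $D=2$ it acts on the remaining heights by $\varphi\to\varphi+sa$.

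This map changes only the edge factors:

- If $D\ge3$, a defect belongs either to a $k$-island with $k<n_*$, or to $\mathcal D_{n_*}$. In both cases $\xi$ and $a$ vanish around it, by properties 3 and 1 respectively. Its indicator is unchanged.
- If $D=2$, on the support of each neutral factor $\xi=0$ and $a$ is constant. The charged factors lie within $L_{n_*}$ of $\mathcal D_{n_*}$, hence outside the supports of $\xi$ and $a$.

Consequently

$$
\frac{Z_\alpha(sq)}{Z_\alpha(0)}\ge\mathbb E\Big[\prod_e\frac{w(\sigma_e+s\Theta_e)}{w(\sigma_e)}\ \Big|\ \alpha\Big], \tag{2.13}
$$

where the product is over the edge factors still present.

Let $B_e=C(1+d(e))^{1-D}$ for $e\in B(z_1,5(\ell+D))$, and $B_e=0$ otherwise, with $C$ as in Lemma 2.6. Then $|\Theta_e|\le B_e$, and $B_e$ is not random. Set

$$
\Gamma=\tfrac\eta4(1+\log\ell)\quad\text{if }D=2,\qquad\Gamma=\tfrac\eta4\quad\text{if }D\ge3 .
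$$

We have $\sum_eB_e^2\le C\Gamma/\eta$ and $\sum_eB_e^4\le C$.

Let $\mathcal A$ be the event that $g(\sigma_e)B_e^2\le1$ for all $e$ and $\sum_eg(\sigma_e)B_e^2\le\Gamma$. By Markov's inequality, for $R$ large,

$$
\mathbb P(\mathcal A^c)\le CR^{-4}+CR^{-2}/\eta\le\eta/4 . \tag{2.14}
$$

We apply Lemma 2.3 to (2.13) for $s=1$ and $s=-1$. The number $Y$ cancels in the product, and we obtain

$$
\sqrt{Z_\alpha(q)Z_\alpha(-q)}\ge Z_\alpha(0)\,\mathbb P(\mathcal A\mid\alpha)\,e^{-\Gamma}.
$$

By (2.12) and the Schwarz inequality,

$$
\sqrt{Z(q)Z(-q)}\ge\int_{\mathcal G}d\alpha\,\sqrt{Z_\alpha(q)Z_\alpha(-q)}\ge Z(0)\,\mathbb P(\mathcal G\cap\mathcal A)\,e^{-\Gamma}.
$$

Finally (1.4), (2.10) and (2.14) give

$$
S(x,y)\ge(1-\eta/2)\,e^{-\Gamma}\rho .
$$

This is at least $(1-\eta)\rho\,\ell^{-\eta}$ for $d=1$, and at least $(1-\eta)\rho$ for $d\ge2$. Theorem 1.1 is proved. ∎
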